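# Dynamo effect beyond the kinematic approximation: a proof of growth and saturation at arbitrarily large Reynolds numbers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Helical forcing of a conducting fluid is expected to amplify a weak large-scale magnetic field until the Lorentz force stops the growth. We prove this for the full three-dimensional magnetohydrodynamic (MHD) equations, in a long periodic box driven by helical pulses with arbitrary phases. No closure or regularity assumption is made. Arbitrarily weak seeds grow exponentially, and the field then stays for all time near a circle of Beltrami fields of explicit amplitude. The result holds for every magnetic Prandtl number, every non-integer dynamo number above threshold, and every band-limited isotropic spectrum of horizontal wave vectors. The kinetic and magnetic Reynolds numbers of the saturated state can be made arbitrarily large. In that state the kinetic and current helicities of the fluctuations agree, and the ratio of mean to fluctuating magnetic energy is the ratio of their length scales.

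## I. INTRODUCTION

Planets, stars and galaxies regenerate their magnetic fields by fluid motion. If the motion is prescribed, the induction equation is linear, and a helical flow amplifies long-wavelength fields without limit through the $\alpha$-effect [1]. Observed fields are bounded and long-lived. A dynamo theory must therefore explain why the growth stops and why the field survives afterwards.

Pouquet, Frisch and Léorat [2] found in a closure that the current helicity of the fluctuations opposes their kinetic helicity. Moffatt [3] calculated saturation by the back-reaction on randomly forced waves. Gilbert and Sulem [4] studied nonlinear mean-field equations obtained by formal expansion, and Sur, Subramanian and Brandenburg [5] computed the quenching of $\alpha$ at small Reynolds numbers. The dependence on resistivity was discussed in Refs. [6]. Brandenburg [7] inferred from simulations and helicity balance that the mean field exceeds equipartition by the scale separation; bounds on the turbulent helicity flux are given in Ref. [8]. Basu [9] argued diagrammatically that the feedback cancels the growth rate for general spectra and Prandtl numbers. These treatments rest on truncations, formal expansions or numerics.

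The rigorous results known to us concern the onset. They include kinematic $\alpha$-dynamos [10] and the recent constructions of kinematic fast dynamos [11]. Gérard-Varet [12] and Bouya [13] proved nonlinear instability of unmagnetised flows through the $\alpha$-effect, and Navarro-Fernández and Villringer [14] proved it for Taylor–Couette flow. Such theorems follow a seed until it leaves a neighbourhood of zero, and do not determine its later fate.

We ask (i) whether the growth and saturation proposed in Ref. [9] can be proved for the full equations and for all time, (ii) what the saturated state is, and (iii) whether small Reynolds numbers or weak supercriticality are needed. For pulsed helical forcing we prove (i), identify the state, and show that neither restriction is needed. Section II recalls the linear theory. Section III states and proves the theorem. Section IV summarises the result and its limits.

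## II. DYNAMO GROWTH: THE LINEAR APPROXIMATION

Let $y=(u,b)$ be the divergence-free velocity and magnetic field. The MHD equations are

$$\partial_ty+N(y,y)+(\nabla\Pi,0)=\mathcal D\Delta y+(f,0),\qquad \mathcal D=\mathrm{diag}(\nu,\eta),\tag{1}$$

where $\Pi$ is the total pressure and

$$N(y,y')=(u\cdot\nabla u'-b\cdot\nabla b',\ u\cdot\nabla b'-b\cdot\nabla u').$$

The box has horizontal periods $2\pi W$ and period $2\pi L$ in $z=x_3$. Both fields have zero spatial mean.

By a *solution* we mean a suitable weak solution [15]. This is a weakly continuous solution in $L^\infty_tL^2_x\cap L^2_tH^1_x$, locally in time, that attains its initial data strongly and obeys the local energy inequality. Such solutions exist globally for all $L^2$ data, and smooth solutions are among them.

Write $y=\bar y+\tilde y$, where the bar is the horizontal average. The mean fields are horizontal and satisfy

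$$\partial_t\bar y=\mathcal D\partial_z^2\bar y+\partial_z\Phi,\qquad \Phi=\Big(\overline{\tilde b_3\tilde b_h-\tilde u_3\tilde u_h},\ \overline{\tilde b_3\tilde u_h-\tilde u_3\tilde b_h}\Big).\tag{2}$$

We identify horizontal vectors with complex numbers, so that $i$ acts on them as a quarter turn. Put $\zeta=z/L$ and $\tau=\eta t/L^2$. Mean-field theory replaces Eq. (2) by an equation for a rescaled mean magnetic field $\beta$:

$$\partial_\tau\beta=\partial_\zeta^2\beta-i\,\partial_\zeta\big(\alpha(|\beta|)\beta\big).\tag{3}$$

In the kinematic approximation $\alpha$ is a constant $D$, the dynamo number. The mode $e^{in\zeta}$ then has growth rate $n(D-n)$, so the field grows without bound if $D>1$. We shall derive Eq. (3) from Eq. (1) with errors controlled for all time, and then determine its nonlinear dynamics.

## III. FORMULATION OF THE DYNAMO PROBLEM WITH PULSED HELICAL FORCING

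**Pulse shape.** Let $\varphi$ be a real $C^1$ function on $[0,\infty)$ with $\varphi(0)=0$ and $|\varphi|+|\varphi'|\le Ce^{-cs}$. Assume that

$$\sigma(\omega)=\Big|\int_0^\infty\varphi(s)e^{-i\omega s}ds\Big|^2$$

is strictly decreasing in $|\omega|$. The functions $\sigma$, $\omega\sigma$ and $S=\omega^2\sigma$ are then bounded and Lipschitz, and $|S'(\omega)|\le C|\omega|$.

**Spectrum.** Let $\mu$ be a rotation-invariant measure of finite mass $m$, supported in an annulus of $\mathbb R^2\setminus\{0\}$. With $\hat k=k/|k|$, define

$$E_k(\beta)=m\,\sigma(k\cdot\beta)(\hat k\cdot\beta)\hat k,\qquad \alpha(\rho)=\int\sigma(\rho k_1)\hat k_1^2\,d\mu,\qquad D=\alpha(0).\tag{4}$$

Then $m^{-1}\int E_k(\beta)\,d\mu=\alpha(|\beta|)\beta$, a bounded Lipschitz function of $\beta$. The function $\alpha$ is smooth and even, and it decreases strictly to zero on $[0,\infty)$. For integers $0<n<D$ let $\rho_n$ solve $\alpha(\rho_n)=n$, and set

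$$\mathcal C_n=\{\rho_ne^{i(n\zeta+\theta)}:\theta\in\mathbb R\}.$$

For example, $\varphi=se^{-s}$ and a single shell $|k|=k_f$ give

$$\alpha(\rho)=D(1+k_f^2\rho^2)^{-3/2},\qquad \rho_n^2=k_f^{-2}\big[(D/n)^{2/3}-1\big].$$

This has the $B^{-3}$ decay found in Refs. [3,5].

**Force.** The pulse amplitude, spacing and duration are

$$A=(\log L)^{3/4},\qquad P=(\log L)^{5/4},\qquad \delta=\big(P/(A^2L)\big)^{1/2}.\tag{5}$$

Choose a list of $M$ wave vectors in $W^{-1}\mathbb Z^2$, with repetitions allowed, whose empirical distribution approximates $\mu/m$. Divide time into *cycles* of length $P$ and *blocks* of $M$ cycles. In each block the list is used once, in any order. During a cycle with wave vector $k$, and with time $t$ measured from its start,

$$f=F(t)\,(e_3\cos\vartheta+\hat k^\perp\sin\vartheta),\qquad \vartheta=k\cdot x+\theta,\qquad \hat k^\perp=e_3\times\hat k .$$

The phase $\theta$ is arbitrary in each cycle, so the phases and the order may be random. This force satisfies $\nabla\times f=|k|f$.

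The basic pulse is

$$F^0(t)=c_kA\,\frac{d}{dt}\varphi(t/\delta),\qquad c_k^2=2(\nu+\eta)m/|k| .$$

We cut off its tail as follows. Let $\dot\psi+\nu|k|^2\psi=F^0$ with $\psi(0)=0$. Let $\chi(t)=\chi_0(t/P)$, where $\chi_0$ is smooth, equals $1$ on $[0,\frac12]$ and vanishes near $1$. Set

$$F=(\partial_t+\nu|k|^2)(\chi\psi).$$

Thus $F=F^0$ up to $t=P/2$, and afterwards $F$ is smaller than any power of $L$. The cutoff returns an unmagnetised fluid exactly to rest, which allows us to treat seeds with no lower bound on their size. The use of pauses to let unwanted modes decay goes back to Backus [16].

**Theorem.** *Fix $\nu,\eta>0$, and fix $\varphi,\mu$ with $D>1$ not an integer. Let $\beta^0(\zeta)$ be smooth and of zero mean, with a nonzero Fourier coefficient for some $0<n<D$. There are constants $\lambda_0,c,C>0$ with the following property.*

*For every $\epsilon>0$ one can choose $W$, the list of wave vectors and $L_0$ so that (a)–(c) hold for all $L\ge L_0$, all $0<\lambda\le\lambda_0$, all phases and orders, and every solution with*

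$$\big\|y(0)-\big(0,\ \delta^{-1}\lambda\beta^0(z/L)\big)\big\|_{L^2}\le\lambda L^{-3}.$$

*(a) Growth and persistence. For all $t\ge0$,*

$$c\min(1,\lambda e^{c\tau})\le\delta\,b_{\rm rms}(t)\le C\min(1,\lambda e^{C\tau}).$$

*(b) Saturation. There is an integer $0<n<D$ such that, for all sufficiently large $t$,*

$$\min_\theta\big\|\delta b(t)-\rho_ne^{i(nz/L+\theta)}\big\|_{\rm rms}\le\epsilon,\qquad \delta\,u_{\rm rms}(t)\le\epsilon .$$

*(c) Balance. Let $\langle\cdot\rangle$ be the average over the box and a sufficiently late block. Put*

$$k_m=\frac nL,\qquad k_f=n\Big/\!\int|k|^{-1}\sigma(\rho_nk_1)\hat k_1^2\,d\mu ,$$

*so that $k_f$ is the shell radius when there is only one shell. Up to factors within $\epsilon$ of $1$,*

$$\langle|\bar b|^2\rangle\simeq\rho_n^2\delta^{-2},\qquad \langle|\tilde u|^2\rangle\simeq\langle|\tilde b|^2\rangle\simeq\frac{k_m}{k_f}\langle|\bar b|^2\rangle,$$

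$$\langle\tilde u\cdot\nabla\times\tilde u\rangle\simeq\langle\tilde b\cdot\nabla\times\tilde b\rangle\simeq k_m\langle|\bar b|^2\rangle .$$

*Moreover, for every $D$ as above, (b) and (c) hold with $n=1$ for $\lambda=1$ and $\beta^0=\rho e^{i\zeta}$, where $\rho>0$ is any fixed number.*

Part (c) gives $\langle|\tilde u|^2\rangle\simeq n\rho_n^2k_f^{-1}(\log L)^{1/4}$. The Reynolds numbers $\tilde u_{\rm rms}/(\nu k_f)$ and $\tilde u_{\rm rms}/(\eta k_f)$ of the saturated state therefore tend to infinity with $L$.

**Conventions.** We write $X\lesssim Y$ for $X\le L^{o(1)}Y$ as $L\to\infty$, with the wave vectors fixed. The symbol $L^{-\infty}$ denotes a quantity smaller than every negative power of $L$. Thus

$$\delta=L^{-1/2+o(1)},\qquad A,\ P,\ e^{CA}\lesssim1,\qquad e^{-cP}=L^{-\infty}.$$

In Secs. III A and III B the constants $c,C$ may depend on $W$ and the wave vectors, and $L^p$ norms are not divided by the volume. Let $\|\cdot\|_{p,\rm loc}$ be the supremum of the $L^p$ norm over $z$-intervals, or slabs, of length $1/\delta$. Define

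$$|||e|||=\delta^{\kappa}\|e\|_2+\delta^{-1/3}\|e\|_{2,\rm loc},\qquad \kappa=1/20 .$$

This norm is translation invariant, so convolution with an integrable kernel is bounded on it. Also,

$$\|e\|_\infty\lesssim a\delta\quad\text{or}\quad\|e\|_2\lesssim a\delta^{1/2}\qquad\Longrightarrow\qquad|||e|||\lesssim a\delta^\kappa.\tag{6}$$

### A. Calculation of $\alpha$

Consider one cycle. Suppose that at its start there are smooth horizontal fields $V=(U,B)(z)$ of zero mean and a number $0<a\le a_*$ such that

$$\begin{gathered}\|B\|_\infty\le a/\delta,\qquad \|U\|_\infty\le a\delta^{-1/4},\\ |||\partial_z^jV|||\le a\quad(1\le j\le4),\qquad \|y(0)-V\|_2\le aL^{-2}.\end{gathered}\tag{H}$$

The constant $a_*$ is fixed in Sec. III C. Put $\mathcal V=\sum_{j=1}^3|\partial_z^jV|$. By (H) and Sobolev's inequality,

$$\|\mathcal V\|_2\lesssim a\delta^{-\kappa},\qquad \|\mathcal V\|_{2,\rm loc}+\|\mathcal V\|_\infty\lesssim a\delta^{1/3}.$$

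At each height define

$$\Omega=k\cdot B,\quad v=k\cdot U,\quad \nu_k=\nu|k|^2,\quad \eta_k=\eta|k|^2,\quad \Gamma=\nu_k+\eta_k,\quad \omega_0^2=\Omega^2+\nu_k\eta_k .$$

Extend $F$ by zero for $t>P$. The local Alfvén wave has amplitudes $g=(\hat u,\hat b)\in\mathbb C^2$ solving

$$\dot g=\mathcal Ag+F\binom10,\qquad g(0)=0,\qquad \mathcal A=\begin{pmatrix}-iv-\nu_k&i\Omega\\ i\Omega&-iv-\eta_k\end{pmatrix}.\tag{7}$$

The corresponding field is $Z_0=\mathrm{Re}(g\,h\,e^{i\vartheta})$, where $h=e_3-i\hat k^\perp\in\mathbb C^3$.

Insert $Z_0$ in the flux (2). Its stress vanishes, because $h_3$ is real and the horizontal part of $h$ is imaginary. Its magnetic flux is $\Phi^0=-\mathrm{Im}(\hat b\hat u^*)\hat k^\perp$. Equation (7) gives

$$\partial_t|\hat b|^2=2\Omega\,\mathrm{Im}(\hat b\hat u^*)-2\eta_k|\hat b|^2 .$$

Hence

$$Q^0(t):=\int_t^\infty\Phi^0\,ds=-\frac{\hat k^\perp}{\Omega}\Big(\eta_k\int_t^\infty|\hat b|^2ds-\tfrac12|\hat b(t)|^2\Big),\tag{8}$$

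with value zero where $\Omega=0$. This is a single-wave form of Keinigs' relation between $\alpha$ and current helicity [17].

**Lemma 1.** *Let $G=\min\{1,\delta(1+|\Omega|+|v|)\}+e^{-ct/\delta}$. Then, for $1\le j\le3$,*

$$\begin{gathered}|g|\le CAe^{-ct},\qquad |g|\lesssim Ge^{-ct},\qquad |\partial_z^jg|\lesssim\mathcal VGe^{-ct},\qquad |\partial_zg|\lesssim t\mathcal V,\\ |g(P)|\le aL^{-\infty},\qquad |\hat b|\lesssim ae^{-ct},\qquad |Q^0(t)|\lesssim a\delta e^{-ct}.\end{gathered}\tag{9}$$

*Furthermore,*

$$Q^0(0)=-\frac{\eta P}{L\delta}\,iE_k(\delta B)+r^0,\qquad |r^0|\lesssim a\delta^{3/2}.\tag{10}$$

*Both $\int_0^\infty|\hat u|^2dt$ and $\int_0^\infty|\hat b|^2dt$ equal $A^2|k|^{-1}\,\delta B\cdot E_k(\delta B)$, up to an error $\lesssim\delta^{1/2}$.*

*Proof.* The Hermitian part of $\mathcal A$ is negative definite. Thus $e^{t\mathcal A}$ and its derivatives in $(\Omega,v)$ are $O(e^{-ct})$, uniformly in $(\Omega,v)$. Duhamel's formula gives $|g|\le CAe^{-ct}$, together with $|\partial_z^jg|\lesssim\mathcal Ve^{-ct}$ and $|\partial_zg|\lesssim t\mathcal V$.

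An integration by parts writes the response to $F^0$ as

$$c_kA\Big[\varphi(t/\delta)+\int_0^t\mathcal Ae^{(t-s)\mathcal A}\varphi(s/\delta)\,ds\Big]\binom10 .$$

This gives the bounds containing $G$. The difference $F-F^0$ contributes only $L^{-\infty}e^{-ct}$, with an extra factor $\min(1,|\Omega|)$ in $\hat b$.

The lower left entry of $e^{t\mathcal A}$ is $O(\min(1,|\Omega|)e^{-ct})$. Therefore

$$|\hat b|\lesssim\delta\big(|\Omega|+|v|\min(1,|\Omega|)\big)e^{-ct}.$$

Equation (8) now gives $|Q^0|\lesssim\delta^2(|\Omega|+v^2)e^{-ct}\lesssim a\delta e^{-ct}$. At $\Omega=v=0$ we have $g(P)=0$ by construction, and the derivatives of $g(P)$ in $(\Omega,v)$ are $L^{-\infty}$. This completes (9).

For the integrals we may replace $F$ by $F^0$. Let $\Delta(\omega)=\omega_0^2-\omega^2+i\Gamma\omega$. Plancherel's theorem gives

$$\int_0^\infty\big(|\hat u|^2,|\hat b|^2\big)dt=\frac{c_k^2A^2}{2\pi}\int\big(\omega^2+\eta_k^2,\ \Omega^2\big)\frac{S(\delta(\omega-v))}{|\Delta(\omega)|^2}\,d\omega .$$

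We use

$$\int\frac{\omega^2d\omega}{|\Delta|^2}=\frac\pi\Gamma,\qquad \int\frac{d\omega}{|\Delta|^2}=\frac{\pi}{\Gamma\omega_0^2},\qquad \frac{\omega^2}{|\Delta|^2}\le\frac{C}{1+(|\omega|-\omega_0)^2}.$$

Since $|S(\delta(\omega-v))-S(\delta\omega)|\le C\delta^2|v|(|\omega|+|v|)$ and $\sigma$ is bounded and Lipschitz,

$$\int\frac{S(\delta(\omega-v))}{|\Delta|^2}d\omega=\frac{\pi\delta^2}{\Gamma}\Big[\sigma(\delta\Omega)+O\Big(\delta\log\frac1\delta+\frac{|v|+v^2}{\omega_0}\Big)\Big].$$

Together with (5), (8) and (H), this proves (10) and the claim for $\hat b$.

For $\hat u$, the term with $\eta_k^2$ is $\lesssim\delta^2(1+v^2)$. In the other term we may replace $S(\delta(\omega-v))$ by $S(\delta\Omega)$, with an error $\lesssim\delta(1+|v|)$. ∎

### B. Control of the nonlinear terms

Let $H_t=e^{t\mathcal D\partial_z^2}$ and $V^+=H_{P/2}\,\bar y(P/2)$. Norms of $y$ at the ends of cycles are understood as essential limits from the left, except at the initial time. The energy inequalities can then be restarted there.

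**Lemma 2.** *Under (H), the remainder $\xi=y-V-Z_0$ satisfies*

$$\sup_{t\le P}\|\xi\|_2^2+\int_0^P\|\nabla\xi\|_2^2\,dt\lesssim a^2\delta^{-2\kappa}.$$

*Moreover $\|y(P)-V^+\|_2\le aL^{-\infty}$, and*

$$V^+=H_PV+\partial_zH_P\big(0,Q^0(0)\big)+\partial_zH_{P/4}(p+\partial_zq),\tag{11}$$

*where*

$$|||p|||+|||q|||\lesssim a\delta^\kappa,\qquad \|p\|_1\lesssim a\delta^{-2\kappa}.$$

*Proof.* **Step 1: an approximate solution.** Put

$$Z=Z_0+\mathrm{Re}\big(i\,\partial_zg\,k|k|^{-2}e^{i\vartheta}\big),\qquad Y=V+Z,\qquad w=y-Y .$$

Both components of $Z$ are divergence free. The residual of $Y$ in Eq. (1), with zero pressure, is

$$\mathcal R=-\mathcal D\partial_z^2V+\mathcal R_1,\qquad |\mathcal R_1|\lesssim\mathcal VGe^{-ct}.$$

Indeed, $N(V,V)=0$, and Eq. (7) cancels all terms that are linear in $Z_0$ and contain no $z$-derivative. The correction to $Z_0$ obeys $(\partial_t-\mathcal A)\partial_zg=(\partial_z\mathcal A)g$. Each remaining term contains a $z$-derivative of $g$ or $V$. In particular this holds for $N(Z,Z)$, because $k\cdot h=0$.

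By (9), $\int_0^P\|\nabla Y\|_\infty dt\le CA$. Gronwall factors are therefore $\lesssim1$.

The error satisfies

$$\partial_tw+N(Y,w)+N(w,Y)+N(w,w)+(\nabla\Pi,0)=\mathcal D\Delta w-\mathcal R.\tag{12}$$

Taking the divergence, and using that $V$ is horizontal and depends only on $z$, gives

$$-\Delta\Pi=\partial_i\partial_j\Sigma_{ij}+\nabla\cdot\Sigma',\qquad |\Sigma|\lesssim G|w|+|w|^2,\qquad |\Sigma'|\lesssim\mathcal V|w|+|\mathcal R|.\tag{13}$$

**Step 2: global and local energy.** Combining the local energy inequality with the equations tested against $Y$ gives the relative inequality

$$\tfrac12\partial_t|w|^2+\nabla\cdot J+\nu|\nabla w_u|^2+\eta|\nabla w_b|^2\le\tfrac12\Delta(\nu|w_u|^2+\eta|w_b|^2)-w\cdot N(w,Y)-w\cdot\mathcal R,$$

where $J=\frac12|w|^2u-(w_u\cdot w_b)b+\Pi w_u$. Integration over the box yields

$$\sup_t\|w\|_2^2+\int_0^P\|\nabla w\|_2^2dt\lesssim a^2\delta^{-2\kappa},\qquad \|w(t)\|_2\lesssim aL^{-2}+ta\delta^{-\kappa}.\tag{14}$$

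The same bounds hold for $\xi$, by (9).

This estimate does not make $w$ small, since the box is long. To obtain local smallness, test with a cutoff in $z$ that equals $1$ on an interval of length $1/\delta$ and is supported in three such intervals. Its first two derivatives are $O(\delta)$.

Only $J_3$ enters. It contains no contribution from the large field $V$, and $\bar\Pi$ drops out because $\bar w_{u,3}=0$. From (13),

$$\|\tilde\Pi\|_2\lesssim\|w\|_2+\|w\|_4^2+\|\mathcal R\|_2 .$$

The inequalities $\|w\|_3^3\le\|w\|_4^2\|w\|_2\le C\|w\|_2^{3/2}\|w\|_{H^1}^{3/2}$ hold uniformly in $L$. By (14), the terms containing derivatives of the cutoff therefore total $\lesssim a^2\delta^{1-3\kappa}$. The source has $\|\mathcal R\|_{2,\rm loc}\lesssim a\delta^{1/3}$, so Gronwall's lemma gives $\|w\|_{2,\rm loc}\lesssim a\delta^{1/3}$.

Let $X(z,t)$ be $\mathcal V$ plus the horizontal $L^2$ norm of $w$. Uniformly over the cycle,

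$$\|X\|_2\lesssim a\delta^{-\kappa},\qquad \|X\|_{2,\rm loc}\lesssim a\delta^{1/3}.\tag{15}$$

**Step 3: the pause.** The mean $\bar w$ solves a one-dimensional heat equation with flux in $L^2_tL^2_z$, so it obeys an energy equality. Subtract this equality from the global inequality for $w$. The result is

$$\begin{aligned}\frac{d}{dt}\|\tilde w\|_2^2+c\|\nabla\tilde w\|_2^2\le{}& C\big(\|\mathcal V\|_\infty+\|Z\|_{W^{1,\infty}}\big)\|\tilde w\|_2^2+C\int|\bar w||\tilde w||\nabla\tilde w|\\&+C\big(\|Z\|_{W^{1,\infty}}\|\bar w\|_2+\|\mathcal R_1\|_2\big)\|\tilde w\|_{H^1}.\end{aligned}$$

Sobolev's inequality in $z$ on unit slabs bounds the integral by $C\|\bar w\|_{2,\rm loc}\|\tilde w\|_{H^1}^2$. For $t\ge P/4$ the first two terms on the right are absorbed using the horizontal Poincaré inequality. The coefficient in the last term is at most $aL^{-\infty}$.

Hence $\|\tilde w\|_2\le aL^{-\infty}$ on $[P/2,P]$. By (9), also $\|\Phi\|_1\le aL^{-\infty}$ there. Duhamel's formula for (2), together with $\|Z(P)\|_2\le aL^{-\infty}$, proves $\|y(P)-V^+\|_2\le aL^{-\infty}$.

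**Step 4: the flux.** The flux equals $(0,\Phi^0)$, plus a term $O(X^2)$, plus cross terms between $Z_0$ and $\xi$. A pointwise bound on the cross terms is too weak, so we use their Alfvénic oscillation.

Only the horizontal Fourier coefficient $\gamma=\overline{\xi e^{-i\vartheta}}$ enters them. By (12) and the equation for $\partial_zg$,

$$\partial_t\gamma=\mathcal A\gamma+\mathcal D\partial_z^2\gamma+r_0+\partial_zr_1,\qquad |r_0|+|r_1|\lesssim\mathcal K*(GX+X^2).\tag{16}$$

Here $\mathcal K$ denotes a Dirac mass plus a periodised kernel $e^{-c|z|}$. To obtain (16), write the terms involving $Z$, and $N(w,w)$, in divergence form. Then solve (13) at wave vector $k$ with the Green function $e^{-|k||z|}/(2|k|)$.

For each Cartesian component $(\gamma_u,\gamma_b)$ of $\gamma$, define

$$\mathsf T=\hat u\gamma_u^*-\hat b\gamma_b^*,\qquad \mathsf K=\hat b\gamma_u^*-\hat u\gamma_b^*,\qquad \mathsf J=\eta_k\hat u\gamma_u^*-\nu_k\hat b\gamma_b^* .$$

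By (2), the cross terms are real-linear combinations of the $\mathsf T$ and $\mathsf K$, with constant coefficients. If $g$ and $\gamma$ both solved the homogeneous equation with matrix $\mathcal A$, we would have

$$\dot{\mathsf K}=2i\Omega\mathsf T-\Gamma\mathsf K,\qquad \dot{\mathsf J}=i\Omega\Gamma\mathsf K-2\nu_k\eta_k\mathsf T,$$

and hence

$$\mathsf T=-\frac{d}{dt}\frac{\mathsf J+i\Omega\mathsf K}{2\omega_0^2},\qquad \mathsf K=-\frac{d}{dt}\frac{\nu_k\eta_k\mathsf K+i\Omega\mathsf J}{\Gamma\omega_0^2}.$$

Restoring the sources in (7) and (16), the cross terms equal

$$-\partial_t(\Theta\gamma)+\Theta\big(\mathcal D\partial_z^2\gamma+r_0+\partial_zr_1\big)+O(|F||\gamma|).$$

Here $\Theta(z,t)$ is a real-linear map that depends linearly on $g$ and satisfies

$$|\Theta|\lesssim\frac{Ge^{-ct}}{1+|\Omega|},\qquad |\partial_z\Theta|+|\partial_z^2\Theta|\lesssim\frac{\mathcal VG}{1+|\Omega|}.$$

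The bound $|v|\lesssim\delta^{-1/4}$ and the estimate $|\partial_zG|\le\delta$ give

$$\frac{G}{1+|\Omega|}\lesssim\delta^{3/4}+e^{-ct/\delta},\qquad \frac{G(z)G(z')}{1+|\Omega(z)|}\lesssim\big(\delta+e^{-ct/\delta}\big)(1+|z-z'|).$$

Move the $z$-derivatives off $\gamma$ and $r_1$, and absorb the factor $1+|z-z'|$ into $\mathcal K$. With $Q=(0,Q^0)+\Theta\gamma$ we obtain, in the sense of distributions,

$$\Phi=-\partial_tQ+e_0+\partial_ze_1+\partial_z^2e_2,\tag{17}$$

where

$$\begin{gathered}|e_0|+|e_1|\lesssim\mathcal K*X^2+\big(\delta+e^{-ct/\delta}\big)\mathcal K*X+|F||\gamma|,\\ |e_2|+|\Theta\gamma|\lesssim\big(\delta^{3/4}+e^{-ct/\delta}\big)X.\end{gathered}\tag{18}$$

**Step 5: the new mean field.** Duhamel's formula gives

$$V^+=H_P\big(V+\bar w(0)\big)+\partial_z\int_0^{P/2}H_{P-t}\Phi\,dt .$$

Insert (17) and use

$$-\int_0^{P/2}H_{P-t}\partial_tQ\,dt=H_PQ(0)-H_{P/2}Q(P/2)-\int_0^{P/2}\mathcal D\partial_z^2H_{P-t}Q\,dt .$$

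Since $g(0)=0$, we have $Q(0)=(0,Q^0(0))$. This proves (11), where $p$ collects $e_0$, $Q(P/2)$ and a primitive of $\bar w(0)$, and $q$ collects $e_1$, $e_2$ and the integral of $Q$. Every term in $p$ and $q$ has been smoothed by the heat flow for a time of at least $P/4$.

It remains to estimate these terms.

- By (15), $\mathcal K*X^2$ has $L^1$ norm $\lesssim a\delta^{-2\kappa}$ and local $L^1$ norm $\lesssim a\delta^{2/3}$. After smoothing, its supremum is $\lesssim a\delta^{2/3}$. Interpolation then gives $|||\cdot|||\lesssim a\delta^{1/3}$.
- The other parts of $e_0$ and $e_1$ have $L^1_tL^2_z$ norm $\lesssim a\delta^{1-\kappa}$. For $|F||\gamma|$ this uses the second bound in (14) and $|F|\lesssim\delta^{-1}e^{-ct/\delta}$. The same $L^2$ bound holds for $Q(P/2)$ and the primitive of $\bar w(0)$. These terms therefore satisfy (6) and have $L^1$ norm $\lesssim a\delta^{-\kappa}$.
- The terms $e_2$ and $\Theta\gamma$ have $L^1_tL^2_z$ norm $\lesssim a\delta^{3/4-\kappa}$, and $\|Q^0\|_\infty\lesssim a\delta$. Both cases are covered by (6).

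These are the required bounds. ∎

### C. The mean-field equation for all time

From now on, $C$ and $c$ do not depend on the list of wave vectors. Keep that list in a fixed annulus, so that the $E_k$ are uniformly bounded and uniformly Lipschitz. Fix

$$a_*=\|\beta^0\|_\infty+C\sup|E_k|+1,$$

with $C$ large enough for the estimate following (20).

Given $\epsilon_1>0$, choose $W$ and the list so that

$$\Big|M^{-1}\sum_kE_k(\beta)-\alpha(|\beta|)\beta\Big|\le\epsilon_1|\beta|\qquad(|\beta|\le a_*).\tag{19}$$

This is possible because empirical measures on fine lattices approximate $\mu/m$ weakly, and the matrices $\sigma(k\cdot\beta)\hat k\otimes\hat k$ form an equicontinuous family.

Start with $V_0=(0,\delta^{-1}\lambda\beta^0)$, where $\lambda\le1$, and define $V_{l+1}=V_l^+$ in cycle $l$. Write $V_l=(U_l,B_l)$ and $\tau_l=l\Delta\tau$, with $\Delta\tau=\eta P/L^2$. Set

$$\beta(\tau)=\delta B_l\quad(\tau_l\le\tau<\tau_{l+1}),\qquad a(\tau)=\sup_{s\le\tau}\|\beta(s)\|_\infty .$$

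Let $\mathcal S_\tau$ be the semiflow of Eq. (3) on continuous functions of zero mean.

**Lemma 3.** *For large $L$, (H) holds in every cycle with $a=a(\tau_l)\le a_*$. For all $\tau\ge0$ and $0\le s\le1$,*

$$\|\beta(\tau+s)-\mathcal S_s\beta(\tau)\|_\infty\le C\epsilon_1\,a(\tau+1).$$

*In addition, $\|\delta b(t)-\beta(\tau)\|_{\rm rms}\le\delta^{1/2}a(\tau)$ and $\delta u_{\rm rms}\le\delta^{1/2}$.*

*Proof.* The initial data satisfy (H), because $\|\partial_z^jV_0\|_\infty\lesssim\lambda\delta$ for $1\le j\le4$. Suppose that (H) holds in the first $l$ cycles, and let $a$ be the largest amplitude used in them.

Iterate (11). The periodic heat kernel obeys

$$\|\partial_z^jH_t\|_{L^r}\le Ct^{-(j+1-1/r)/2}e^{-ct/L^2}\qquad(j\ge1).$$

Sum over the times $t=P/4+l'P$ or $t=P+l'P$, with $l'\ge0$. The sums of $\|\partial_z^jH_t\|_1$ for $j\ge2$, of $\|\partial_zH_t\|_\infty$ and of $\|\partial_z^2H_t\|_2$ are all $\lesssim1$. The sum of $\|\partial_zH_t\|_1$ is $\lesssim L$. Consequently, uniformly in $l$,

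$$|||\partial_z^jV_l|||\lesssim a\delta^\kappa\quad(1\le j\le4),\qquad \|U_l\|_\infty\lesssim a\delta^{-2\kappa}.$$

The bound on $U_l$ uses the absence of stress in the main term of (11). Each estimate improves its counterpart in (H) by a power of $\delta$. Lemma 2 supplies the last condition in (H).

Using (10) in the magnetic component gives

$$\beta(\tau_l)=e^{\tau_l\partial_\zeta^2}\lambda\beta^0-i\Delta\tau\sum_{l'<l}\partial_\zeta e^{(\tau_l-\tau_{l'})\partial_\zeta^2}E_{k(l')}\big(\beta(\tau_{l'})\big)+O(a\delta^{1/3})\tag{20}$$

in the supremum norm. The error from $r^0$ is $\lesssim\delta L\,a\delta^{3/2}$, and that from $p,q$ is $\lesssim a\delta^{1-2\kappa}$. The kernel of $\partial_\zeta e^{\tau\partial_\zeta^2}$ has $L^1$ norm at most $C\tau^{-1/2}e^{-c\tau}$. Thus (20) gives $\|\beta(\tau_l)\|_\infty\le a_*$, which closes the induction.

Equation (11) also shows that $\beta$ changes by $o(1)a$ over one block. Freezing the kernel on each block, discarding the last incomplete block, and passing from a sum to an integral cost $O((M\Delta\tau)^{1/2}a)$. By (19),

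$$\beta(\tau)=e^{\tau\partial_\zeta^2}\lambda\beta^0-i\int_0^\tau\partial_\zeta e^{(\tau-s)\partial_\zeta^2}\alpha(|\beta|)\beta\,ds+r(\tau),\qquad \|r(\tau)\|_\infty\le C\epsilon_1a(\tau).$$

Restart this formula at $\tau$ and compare it with the mild form of Eq. (3). The singular Gronwall inequality gives the first estimate of the lemma. The rms bounds follow from (9), (H) and Lemma 2. ∎

### D. Suppression of growth rate: nonlinear feedback

Norms on the $\zeta$-circle are now normalised by its length. Let $\beta_n$ denote Fourier coefficients. Define

$$\mathcal F(\beta)=\frac1{2\pi}\int\Psi(|\beta|)\,d\zeta-\frac12\sum_{n\ne0}\frac{|\beta_n|^2}{n},\qquad \Psi(\rho)=\int_0^\rho\frac{s\,ds}{\alpha(s)}.\tag{21}$$

The second term is proportional to the magnetic helicity of the mean field. Thus $\mathcal F$ resembles Woltjer's energy–helicity functional [18], with the energy density adapted to the quenching law. We have not found this functional in the literature.

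**Lemma 4.** *Along solutions of Eq. (3),*

$$\frac{d\mathcal F}{d\tau}\le-\frac1D\big\|\partial_\zeta\beta-i\alpha(|\beta|)\beta\big\|_2^2.\tag{22}$$

*The function $d(x)=\mathcal F(x)-\mathcal F(\mathcal S_1x)$ is nonnegative and vanishes exactly on $\{0\}\cup\bigcup_n\mathcal C_n$. The values $\mathcal F_n$ of $\mathcal F$ on $\mathcal C_n$ satisfy $\mathcal F_1<\mathcal F_2<\dots<0$. For some $\rho_*>0$,*

$$d(x)\ge c\|x\|_2^2\qquad\text{whenever }\|x\|_\infty\le\rho_*.\tag{23}$$

*Proof.* The nonlinearity is smooth and globally Lipschitz. Solutions are therefore global and smooth for $\tau>0$. By Duhamel's formula, $\mathcal S_1$ is compact, $\mathcal S_s$ is uniformly Lipschitz in $L^2$ and $L^\infty$ for $s\le1$, and $\|\mathcal S_1x\|_\infty\le C\|x\|_2$.

Put $\mathsf v=\partial_\zeta\beta-i\alpha\beta$, so that $\partial_\tau\beta=\partial_\zeta\mathsf v$. The gradient of $\mathcal F$ is $\beta/\alpha-i\partial_\zeta^{-1}\beta$.

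Let $\mathsf M$ be the Jacobian of the planar map $\beta\mapsto\beta/\alpha(|\beta|)$. It is symmetric, with radial eigenvalue $(\rho/\alpha)'$ and tangential eigenvalue $1/\alpha$. Both are at least $1/D$. Since $i\beta$ is tangential, $\mathsf M(i\alpha\beta)=i\beta$. Hence

$$\partial_\zeta\big(\beta/\alpha-i\partial_\zeta^{-1}\beta\big)=\mathsf M\,\partial_\zeta\beta-i\beta=\mathsf M\mathsf v .$$

Integration by parts gives $d\mathcal F/d\tau=-(2\pi)^{-1}\int\mathsf v\cdot\mathsf M\mathsf v\,d\zeta$, which proves (22).

If $\mathsf v=0$, then $|\beta|$ is constant. Periodicity forces either $\beta=0$ or $\beta\in\mathcal C_n$ for some $n$. Moreover,

$$\mathcal F_n=\min_\rho\big[\Psi(\rho)-\rho^2/(2n)\big],$$

which is negative and strictly increasing in $n$.

Since $D$ is not an integer, $|n-D|\ge c|n|$ for every integer $n$. For small fields this gives $\|\mathsf v\|_2\ge c\|\partial_\zeta\beta\|_2$. Also $|\frac{d}{d\tau}\|\beta\|_2^2|\le C\|\partial_\zeta\beta\|_2^2$. With Poincaré's inequality, this implies $\|x\|_2^2\le C\int_0^1\|\partial_\zeta\mathcal S_sx\|_2^2ds$, and (23) follows. ∎

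*Proof of the Theorem.* For integers $j\ge0$ put $x_j=\beta(j)$ and $s_j=\max_{i\le j}\|x_i\|_\infty$. If $\epsilon_1$ is small, Lemma 3 gives

$$a(j+1)\le Cs_j,\qquad \|x_{j+1}-\mathcal S_1x_j\|_\infty\le C\epsilon_1s_j .$$

Consequently,

$$\mathcal F(x_{j+1})\le\mathcal F(x_j)-d(x_j)+C\epsilon_1s_j^2.\tag{24}$$

**Growth.** The quadratic part of $\mathcal F$ is $\frac12\sum(D^{-1}-n^{-1})|\beta_n|^2$. It is negative exactly on the linearly growing modes, and all other modes decay. Along the linear evolution of $\beta^0$ it therefore tends to $-\infty$.

Choose an integer time $j_0$ at which it is below $-2$. For sufficiently small $\lambda_0$ and $\epsilon_1$, comparison with the linear evolution gives

$$\mathcal F(x_{j_0})\le-\lambda^2,\qquad s_{j_0}\le C\lambda\le\rho_* .$$

We claim that, for a small fixed $c_0$, the inequality

$$-\mathcal F(x_j)\ge c_0s_j^2\tag{25}$$

passes from $j$ to $j+1$ whenever $s_j\le\rho_*$.

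Since $-\mathcal F(x)\le\frac12\|x\|_2^2$, inequality (25) gives $\|x_j\|_2^2\ge2c_0s_j^2$. Taking $\epsilon_1\ll c_0$ in (24), and using (23), we obtain

$$-\mathcal F(x_{j+1})\ge-\mathcal F(x_j)+\tfrac c2\|x_j\|_2^2,\qquad \|x_{j+1}\|_\infty\le C\|x_j\|_2 .$$

The constants $c,C$ here do not depend on $c_0$. The claim follows if $c_0\le c/(2C^2)$.

The same inequality shows that $-\mathcal F$ increases by a factor of at least $1+c$ at each step. Thus $s_j$ exceeds $\rho_*$ after $O(1+\log(1/\lambda))$ steps. At that time $\mathcal F(x_j)\le-c_1$, where $c_1>0$ is independent of $\lambda$ and $\epsilon$. Decrease $c_1$ so that $-c_1$ lies above all the $\mathcal F_n$.

**Saturation.** We use a standard argument for approximate orbits of gradient-like systems [19]. For $j\ge1$, the point $x_j$ lies within $C\epsilon_1$ of the fixed compact set

$$K=\overline{\mathcal S_1\{\|x\|_\infty\le a_*\}} .$$

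Take $\epsilon_2>0$ small compared with the gaps between $0$, $-c_1$ and the $\mathcal F_n$. Call a value *regular* if it is at least $\epsilon_2$ away from $0$ and from every $\mathcal F_n$. By compactness, $d$ has a positive lower bound at points near $K$ whose $\mathcal F$-value is regular.

Choose $\epsilon_1$ small enough. Then (24) shows that $\mathcal F(x_j)$ drops by a fixed amount whenever it is regular, and never rises by as much as $\epsilon_2$. It therefore cannot cross upwards any level at distance at least $2\epsilon_2$ from $0$ and all the $\mathcal F_n$. In particular, $\mathcal F(x_j)\le-c_1$ from now on.

Since $\mathcal F$ is bounded below, the sequence visits some interval $|\mathcal F-\mathcal F_n|<\epsilon_2$ infinitely often. Neither level $\mathcal F_n\pm2\epsilon_2$ can be crossed upwards, so eventually $|\mathcal F(x_j)-\mathcal F_n|\le2\epsilon_2$. Equation (24) then gives $d(x_j)\le5\epsilon_2$.

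By compactness and Lemma 4, these conditions place $x_j$ arbitrarily close to $\mathcal C_n$ when $\epsilon_2$ and $\epsilon_1$ are small. Lemma 3 extends this to intermediate times and to the full field $b$. This proves (b).

For (a), the upper bound follows from $s_{j+1}\le Cs_j$ and $s_j\le a_*$. For $j\ge j_0$ we have shown

$$\|x_j\|_2\ge c\min(1,\lambda e^{cj}),\qquad \|x_j\|_2\ge cs_j .$$

Lemma 3 gives $\|x_{j+1}\|_2\le C\|\beta(\tau)\|_2+C\epsilon_1s_{j+1}$ for $j\le\tau\le j+1$, so the lower bound holds between integer times. Before $j_0$ it follows from the growing Fourier mode of the linear approximation. The rms estimate in Lemma 3 transfers these bounds to $b$.

If $\lambda=1$ and $\beta^0=\rho e^{i\zeta}$, Eq. (3) reduces to $\dot\rho=(\alpha(\rho)-1)\rho$, whose solution tends to $\rho_1$. By Lemma 3, at some fixed time $\mathcal F(x_j)$ is closer to $\mathcal F_1$ than to any other $\mathcal F_n$ or to $0$. The preceding argument then gives $n=1$.

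**Balance.** By Lemma 2, $\xi$ makes a vanishing contribution to the averages in (c). The same holds for $z$-derivatives of $Z_0$, by (9). The two components of $Z_0$ have squared lengths $|\hat u|^2$ and $|\hat b|^2$, and helicities $|k||\hat u|^2$ and $|k||\hat b|^2$.

Average the last statement of Lemma 1 over a block. If the list approximates $\mu/m$ closely enough, and $\beta$ is close enough to $\mathcal C_n$, then

$$\langle|\tilde u|^2\rangle\simeq\langle|\tilde b|^2\rangle\simeq\frac{A^2}{P}\,\frac{n\rho_n^2}{k_f},\qquad \langle\tilde u\cdot\nabla\times\tilde u\rangle\simeq\langle\tilde b\cdot\nabla\times\tilde b\rangle\simeq\frac{A^2}{P}\,\alpha(\rho_n)\rho_n^2 .$$

Since $A^2/P=1/(\delta^2L)$, $\alpha(\rho_n)=n$ and $\langle|\bar b|^2\rangle\simeq\rho_n^2\delta^{-2}$, this is (c). ∎

## IV. SUMMARY

We have proved that a forced three-dimensional MHD system amplifies arbitrarily weak seeds and sustains the resulting large-scale field for all time. The conclusion holds for every suitable weak solution from the stated data and for every realisation of the phases.

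The theorem gives a precise form to the picture of Ref. [9]. The Lorentz force reduces $\alpha$ until it balances diffusion, $\alpha(\rho_n)=n$. The kinetic and current helicities of the fluctuations then agree to leading order. The energy ratio $k_f/k_m$ of Ref. [7] follows from the equations of motion. None of this requires a small Reynolds number, a particular Prandtl number or proximity to threshold.

The scope of the result is limited in four ways.

- The box is long and the forcing is intermittent. The fluctuations are large-amplitude Alfvén waves. Developed turbulence, and the Gaussian white noise of Ref. [9], are not covered.
- The rms Reynolds numbers become large in the magnetised stage, when the waves resonate with the pulses. They grow only as $(\log L)^{1/8}$.
- Growth occurs on the resistive time $L^2/\eta$, so this is a slow dynamo.
- The field remains near a circle of Beltrami states, and its phase may drift. For $1<D<2$ necessarily $n=1$. For $D>2$ we have not determined which $n$ a given weak seed selects.
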